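\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\title{Quasineutral limit with large plasma oscillations:\\ critical amplitude, wave driven flows and global dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\wt}{\tilde w}
\newcommand{\Et}{\tilde E}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}

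\newtheorem{theorem}{Theorem}[section]
\newtheorem{Main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

\begin{abstract}
We study the quasineutral limit of an electron fluid in the whole space, for smooth ill prepared data without symmetry. The plasma oscillations may become unbounded as the Debye length $\la$ vanishes. For the Euler Poisson system we control oscillations of any amplitude $1\le a\ll 1/\la$ up to times of order $1/(\la a^2)$. On this scale the flow converges to a nonlinear envelope equation coupled, through the Stokes drift, to an incompressible fluid. The same holds for the Navier Stokes Poisson Korteweg system with $a=\la^{-1/2}$. It follows that the classical limit to the incompressible Euler or Navier Stokes equations holds for amplitudes $o(\la^{-1/2})$ and fails at the amplitude $\la^{-1/2}$. In three dimensions we also construct global smooth irrotational Euler Poisson flows, uniformly in $\la$. They exist for all data below a threshold independent of $\la$ and, when $\la$ is small, for open sets of data with arbitrarily large Mach number.
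\end{abstract}

\tableofcontents

\section{Introduction and plan of the paper}
\subsection{Introduction}
When the electrons of a plasma are displaced from the ions, the electric force pulls them back and they oscillate at the plasma frequency. If the ions form a fixed uniform background, a standard fluid description is
\begin{align}
&\partial_t\rho+\dive(\rho u)=0,\label{1}\\
&\partial_t(\rho u)+\dive(\rho u\otimes u)+\nabla p(\rho)=\rho\nabla\Phi+\mu\dive(\rho D(u))+\kappa\rho\nabla\Delta\rho,\label{2}\\
&\la^2\Delta\Phi=\rho-1 .\label{3}
\end{align}
Here $x\in\R^d$, $\rho$ is the \emph{electron density}, $u$ the \emph{velocity}, $\Phi$ the \emph{electrostatic potential}, $p$ the \emph{pressure} and $D(u)=(\nabla u+\nabla u^T)/2$. When the \emph{viscosity} $\mu$ and the \emph{capillarity} $\kappa$ are positive, this is the Navier Stokes Poisson Korteweg system. When both vanish, it is the Euler Poisson system.

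The parameter $\la$ is the scaled \emph{Debye length}, which is very small in most plasmas. Setting $\la=0$ gives $\rho=1$ and the equations of an incompressible fluid. For general data, however, the gradient part of $u$ and the field $\la\nabla\Phi$ exchange energy at the frequency $1/\la$, and the limit $\la\to0$ is singular.

These oscillations were analyzed for kinetic and pressureless models by Grenier \cite{Gr96}, Masmoudi \cite{Mas01} and Loeper \cite{Lo05}. For fluids with pressure we refer to \cite{W04} for well prepared data and to \cite{WJ06,JLL09} for general data. For capillary fluids see \cite{BDD05,LY15}. Donatelli and Marcati considered weak solutions with ill prepared data. In \cite{DM12} they described the oscillations of the electric field by defect measures, and in \cite{DM15} they proposed to control them by the dispersion due to capillarity. Two questions lie behind those papers.
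\begin{itemize}
\item When does the self interaction of the plasma oscillations change the limit flow?
\item When does dispersion control the oscillations?
\end{itemize}

To our knowledge, the existing results on ill prepared data for the undamped system treat oscillations of bounded amplitude on bounded time intervals. For smooth solutions neither effect is visible in that regime. The leading quadratic force is a gradient, so the pressure absorbs it. Moreover, without viscosity the linearized frequency is $(\la^{-2}+|\xi|^2+\kappa|\xi|^4)^{1/2}$. At a fixed wave number the group velocity is therefore $O(\la)$, and dispersion needs a time $1/\la$ to act. In particular the gradient part of the linearized flow does not tend to zero strongly on a fixed time interval. This is at odds with item (ii) of the Main Theorem in \cite{DM15}, and we use no result of that paper.

We answer both questions, for smooth solutions, by going to the amplitudes and times at which the two effects appear. Main Theorem \ref{M1} shows that oscillations of amplitude $a$ evolve nonlinearly on the time scale $1/(\la a^2)$, and that they drive the fluid with a velocity of order $\la a^2$. It identifies the limit system and proves convergence on its whole lifespan. The amplitude $\la^{-1/2}$ is thus the exact threshold for the classical quasineutral limit (Corollary \ref{cor}). At this threshold, irrotational oscillations of a viscous plasma create vorticity of order one. Main Theorem \ref{M2} shows that in three dimensions dispersion prevents shocks for all time whenever it controls the envelope. This includes open sets of data with arbitrarily large Mach number.

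For $\la=1$, small irrotational Euler Poisson flows are global by the theorem of Guo \cite{Guo98}. See \cite{GMP13,IP13,HY23} for extensions, \cite{IL18} for the lifespan with vorticity, and \cite{GT99} for blow up from large data. After rescaling, the three dimensional theorems require $\|u_0\|_{L^2}\lesssim\la^{3/2}$, so they cover no fixed nonzero datum as $\la\to0$. The recent large data results \cite{PSX26,CJ26} rely on strong damping. Schr\"odinger type approximations have been justified for other plasma models and scalings in \cite{Te07,LP19}.

The limit system has formal antecedents in physics. Dawson \cite{Da59} computed the nonlinear frequency shift of radial oscillations, and Kuznetsov \cite{Ku76} derived averaged equations with electron nonlinearities. The coupling of vorticity to a Stokes drift is the mechanism found for water waves by Craik and Leibovich \cite{CL76}. Two way models of that type are derived formally in \cite{VY26,Ga26}.

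The main difficulty is the uniform estimate. A direct energy estimate grows like $e^{Cat}$, while we need $e^{C\la a^2t}$. The system is quasilinear, and the gain must be uniform from frequencies of order one, where the waves hardly disperse, to frequencies beyond $1/\la$, where they behave like sound. In addition the vorticity, which does not oscillate, is much smaller than the waves and must be kept so. We use the normal forms of Shatah \cite{Sh85} as corrections of the energy, in the spirit of \cite{HITW15,IP13,Zh19}, and we build a separate correction for the vorticity from the electric field. The limit is then found by second order averaging; compare \cite{Sc94} for the first order. For large times we combine the energy estimate with Strichartz estimates, as is done for $\la=1$ in \cite{Zh19,HY23}. The idea of transferring scattering from a limit equation comes from the nonrelativistic limit of semilinear equations \cite{Na02}.

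The paper is organized as follows. Section 2 contains the statements and Section 3 the tools. In Section 4 we prove the uniform estimates. In Section 5 we derive the limit system. Section 6 deals with dispersion for large times, and Section 7 completes the proofs.

\section{Statement of the problem and Main Results}

Throughout, $d\in\{2,3\}$ and $p$ is smooth on $(0,\infty)$, normalized by $p'(1)=1$. We write $Q=\nabla\Delta^{-1}\dive$ and $P=I-Q$. A function is called \emph{smooth} if it belongs to $H^k(\R^d)$ for every $k$. The integer $N$ is a large absolute constant, fixed in Section 3.

The amplitude $a=a(\la)$ satisfies
\[
a\ge1,\qquad \e:=\la a\to0,\qquad a^{-2}\to\sigma\in[0,1]\qquad\text{as }\la\to0 .
\]
We consider two cases.
\begin{itemize}
\item[\bf(I)] $\mu=\kappa=0$, and $a$ is any such amplitude.
\item[\bf(V)] $\mu,\kappa>0$ are fixed and $a=\la^{-1/2}$.
\end{itemize}
The data $u_0^\la$ and $\nabla\Phi^\la_0$ are smooth, and $\rho^\la_0=1+\la^2\Delta\Phi^\la_0$. We assume that, for some smooth $A_0$ and $V_0$,
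\begin{equation}\tag{\bf ID}\label{ID}
\frac{Qu^\la_0+i\la\nabla\Phi^\la_0}{2a}\longrightarrow A_0,\qquad
\frac{Pu^\la_0}{\la a^2}\longrightarrow V_0\qquad\text{in }H^{N+2}(\R^d).
\end{equation}
Limits may be taken along any sequence $\la\to0$.

\begin{remark}\label{loc}
For fixed $\la$ we use the classical local theory, see \cite{Maj84} in case (I) and \cite{HL96,DD01,LY15} in case (V). The electric field is a lower order unknown, because $\la^2\partial_t\nabla\Phi=-Q(\rho u)$. Smooth data with $\rho_0$ close to $1$ generate a unique smooth solution. It continues as long as $\rho$ stays close to $1$ and $(\rho-1,u,\nabla\Phi,\sqrt\kappa\,\nabla\rho)$ stays bounded in $H^N$.
\end{remark}

The unknowns of the limit system are a complex gradient field $A$, the \emph{envelope}, and a real solenoidal field $V$. They depend on the slow time $\tau=\la a^2t$ and solve
\begin{equation}\label{lim}
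\begin{aligned}
&\partial_\tau A+Q(V_L\cdot\nabla A)=\frac{\mu+i\sigma}{2}\Delta A+i\cN(A),\\
&\partial_\tau V+L_{V_L}V=\frac\mu2\Delta V+2\mu P\im(\Delta A\cdot\nabla\bar A),\\
&V_L=V+PV_S,\qquad V_S=2\im(\bar A\cdot\nabla A).
\end{aligned}
\end{equation}
The field $V_S$ is the \emph{Stokes drift}. Summing over repeated indices, we have set
\begin{align*}
L_XY&=P(X\cdot\nabla Y+Y_k\nabla X_k),\\
\cQ(X,Y)&=Q(X\dive Y-X\cdot\nabla Y),\\
\cN(A)&=Q\big(\Theta(\nabla A)\bar A\big)-\tfrac13\cQ\big(\bar A,\cQ(A,A)\big),\\
\Theta(M)&=M^2-(\tr M)M+\tfrac12\big((\tr M)^2-\tr M^2\big)I .
\end{align*}
For $d=3$, $L_XY=P(\curl Y\times X)$ and $\Theta(M)$ is the cofactor matrix of a symmetric $M$. For $d=2$, $\Theta=0$. By Lemma \ref{limwp} below, \eqref{lim} has a unique smooth solution with data $(A_0,V_0)$ on a maximal interval $[0,\tau^*)$.

\begin{Main}\label{M1}
Assume \eqref{ID} and either {\rm(I)} or {\rm(V)}, and let $\tau_0<\tau^*$. Then the following holds for $\la$ small.
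\begin{itemize}
\item[\bf(i)] The smooth solution of \eqref{1}--\eqref{3} exists for $0\le t\le\tau_0/(\la a^2)$. On this interval $a^{-1}(Qu^\la,\la\nabla\Phi^\la)$ and $(\la a^2)^{-1}Pu^\la$ are uniformly bounded in $H^N$, and $\|\rho^\la-1\|_{H^{N-1}}\le C\la a$.
\item[\bf(ii)] Uniformly on this interval, in $H^{N-1}$,
\[
\frac{Qu^\la+i\la\nabla\Phi^\la}{2a}-e^{-it/\la}A(\la a^2t)\longrightarrow0,\qquad
\frac{Pu^\la}{\la a^2}-V(\la a^2t)\longrightarrow0 .
\]
\item[\bf(iii)] As functions of $\tau\in[0,\tau_0]$, the particle paths of $u^\la$ converge uniformly to those of $V_L$.
\end{itemize}
\end{Main}

For $a=\la^{-1/2}$ we have $\tau=t$, and we obtain the range of validity of the classical limit.

\begin{corollary}\label{cor}
Let either $\mu=\kappa=0$ or $\mu,\kappa>0$. Let the data be smooth, with $Pu_0^\la\to V_0$ in $H^{N+2}$ and $V_0$ smooth.
\begin{itemize}
\item[\bf(i)] If $\|(Qu_0^\la,\la\nabla\Phi^\la_0)\|_{H^{N+2}}=o(\la^{-1/2})$, then $Pu^\la$ converges in $H^{N-1}$ to the smooth solution of
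\begin{equation}\label{NS}
\partial_tV+P(V\cdot\nabla V)=\tfrac\mu2\Delta V,\qquad V(0)=V_0,
\end{equation}
uniformly on every compact subinterval of its lifespan.
\item[\bf(ii)] For every $\delta>0$ there are data with $\|(Qu_0^\la,\la\nabla\Phi^\la_0)\|_{H^{N+2}}\le\delta\la^{-1/2}$ for which $Pu^\la$ converges to a field that does not solve \eqref{NS}. If $\mu>0$, these data can be taken irrotational.
\item[\bf(iii)] Let $\mu=\kappa=0$ and $\la^{-1/2}\ll a\ll\la^{-1}$. There are irrotational data satisfying \eqref{ID} and times $t_\la\to0$ such that $a^{-1}\|\nabla u^\la(t_\la)\|_{L^\infty}\to\infty$.
\end{itemize}
\end{corollary}

The second main result concerns irrotational Euler Poisson flows in $\R^3$, with $a=1$. Put
\[
\Lambda=(1-\la^2\Delta)^{1/2},\qquad \cU=u+i\Lambda(\la\nabla\Phi).
\]
The $H^N$ norm of $\cU$ is equivalent to that of $(u,\la\nabla\Phi,\rho-1)$, uniformly in $\la$. We say that a global solution \emph{scatters} if $e^{it\Lambda/\la}\cU(t)$ converges in $H^{N-1}$ as $t\to\infty$. We call a smooth gradient field $A_0$ \emph{dispersive} if the solution of \eqref{lim} with $\mu=0$, $\sigma=1$, $V=0$ is global and belongs to $L^2(0,\infty;W^{k,6})$ for every $k$.

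\begin{Main}\label{M2}
Let $d=3$ and $\mu=\kappa=0$, and consider smooth irrotational data.
\begin{itemize}
\item[\bf(i)] There is $\delta_0>0$ such that, for every $\la\in(0,1]$, data with $\|\cU(0)\|_{H^N}\le\delta_0$ generate a global smooth solution. It scatters, and $\sup_t\|\cU(t)\|_{H^N}\le C\|\cU(0)\|_{H^N}$ with $C$ independent of $\la$.
\item[\bf(ii)] Let $A_0$ be dispersive. There are $\delta_1,\la_1>0$ such that, for $\la\le\la_1$, all data with $\|u_0+i\la\nabla\Phi_0-2A_0\|_{H^{N+2}}\le\delta_1$ generate a global smooth solution which scatters. If \eqref{ID} holds with $a=1$, then
\[
\sup_{t\ge0}\big\|e^{it\Lambda/\la}\cU(t)-2e^{-i\la t\Delta/2}A(\la t)\big\|_{H^{N-1}}\longrightarrow0 .
\]
\item[\bf(iii)] For every radial Schwartz function $g$, the field $A_0=e^{i\nu|x|^2/2}g(x)\,x$ is dispersive for all large $\nu$. Hence, for every $L$, there is a ball of data, independent of $\la$ and with Mach number larger than $L$, whose solutions are global and smooth for all small $\la$.
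\end{itemize}
\end{Main}

\begin{remark}
The data in the balls of (ii) and (iii) need not be symmetric. We do not claim that every $A_0$ is dispersive. For radial fields this is a question about the defocusing cubic Schr\"odinger equation in $\R^5$, see \eqref{NLS5}. That equation is energy supercritical, and blow up is known for higher powers \cite{BCGS26}. We also do not treat the case $\mu=0<\kappa$, in which the dispersion relation has quadratic resonances.
\end{remark}

\section{Notations and Mathematical tools}
\subsection{Notations}
\begin{itemize}
\item[a)] $F\lesssim G$ and $F=O(G)$ mean $|F|\le CG$ with $C$ independent of $\la\in(0,1]$ and of $\e$. We write $O_2(G)$ for a function whose $L^2$ norm is $O(G)$.
\item[b)] For a multi-index $\alpha$ we put $f_\alpha=\partial^\alpha f$; Latin indices denote components. The norm $\|f\|_k^2=\sum_{|\alpha|\le k}\|f_\alpha\|_{L^2}^2$ has scalar product $\langle\cdot,\cdot\rangle_k$. The dot product of complex vectors is bilinear.
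\item[c)] We use freely the Moser estimates for products, compositions and commutators \cite{Maj84}, in particular
\[
\|[\partial^\alpha,f]g\|_{L^2}\lesssim\|\nabla f\|_{L^\infty}\|g\|_{k-1}+\|g\|_{L^\infty}\|f\|_k,\qquad|\alpha|\le k .
\]
\item[d)] For $k\ge1$, $W^{k,6}$ is an algebra and $H^{k+1}\subset W^{k,6}\subset W^{k-1,\infty}$. The operators $P$, $Q$, $\Lambda^{-1}$ and $\la\nabla\Lambda^{-1}$ are bounded on $W^{k,6}$, uniformly in $\la$.
\end{itemize}

\subsection{Mathematical tools}
\subsubsection{Two bilinear forms}
Besides $\cQ$ we use $\cP(X,Y)=P(X_k\nabla Y_k)$. We have
\[
\dive\cQ(X,Y)=\dive X\dive Y-\partial_jX_k\partial_kY_j,\qquad \curl\cP(X,Y)=\nabla X_k\wedge\nabla Y_k .
\]
Hence $\cQ$ is symmetric, $\cP$ is antisymmetric, and neither loses derivatives: for $k\ge1$,
\begin{equation}\label{null}
\|\cP(X,Y)\|_k+\|\cQ(X,Y)\|_k\lesssim\|X\|_{W^{1,\infty}}\|Y\|_k+\|Y\|_{W^{1,\infty}}\|X\|_k .
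\end{equation}
Directly from the definitions,
\begin{equation}\label{PQ}
P(X\cdot\nabla Y)=\cP(X,Y)\ \text{ if }Y=QY,\qquad Q(X\cdot\nabla Y)=-\cQ(X,Y)\ \text{ if }Y=PY .
\end{equation}
Finally, $L_X$ is $P$ composed with the Lie derivative of one-forms, which preserves gradients. Therefore
\begin{equation}\label{Lie}
L_XL_Y-L_YL_X=L_{X\cdot\nabla Y-Y\cdot\nabla X}.
\end{equation}

\subsubsection{Normal form operators}
Let $\cS^r$ be the class of symbols with $|\partial_x^\beta\partial_\xi^\alpha b|\le C_{\alpha\beta}\langle\xi\rangle^{r-|\alpha|}$. We need two standard facts \cite[Section 18.1]{Ho85}. An operator with symbol in $\cS^0$ is bounded on $H^{-1}$, $L^2$ and $H^1$. Its commutator with an operator with symbol in $\cS^1$ is bounded on $L^2$. The norms are controlled by finitely many seminorms, bilinearly in the case of the commutator.

The symbol $\Lambda(\xi)=\langle\la\xi\rangle$ satisfies $|\partial^\alpha\Lambda|\lesssim\la^{|\alpha|}\Lambda^{1-|\alpha|}$, and $\la/\Lambda\le\langle\xi\rangle^{-1}$. Thus $\Lambda\in\cS^1$ and $\nabla\Lambda,\ \Lambda^{-1},\ \la\xi\Lambda^{-1}\in\cS^0$, uniformly in $\la$.

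Given signs $\iota_0,\iota_1,\iota_2\in\{\pm1\}$, set
\begin{gather*}
\Omega(\eta,\xi)=\iota_0\Lambda(\eta)+\iota_1\Lambda(\xi)+\iota_2\Lambda(\xi+\eta),\\
B(f,g)(x)=(2\pi)^{-2d}\iint e^{ix\cdot(\xi+\eta)}\frac{\hat f(\eta)\hat g(\xi)}{\Omega(\eta,\xi)}\,d\eta\,d\xi .
\end{gather*}
By construction,
\begin{equation}\label{hom}
\iota_0B(\Lambda f,g)+\iota_1B(f,\Lambda g)+\iota_2\Lambda B(f,g)=fg .
\end{equation}

\begin{lemma}\label{symb}
The operator $B_f=B(f,\cdot)$ has a symbol in $\cS^0$. Each of its seminorms is $O(\|f\|_{W^{k,\infty}})$ for some $k$ depending only on the seminorm. If $\iota_1=\iota_2$, the same is true of $B_f\Lambda$.
\end{lemma}

\begin{proof}
Call $\varphi(\eta,\xi)$ admissible if for all $\alpha,\beta$ there is $l$ such that $|\partial_\eta^\beta\partial_\xi^\alpha\varphi|\lesssim\langle\xi\rangle^{-|\alpha|}\langle\eta\rangle^{l}$. The reciprocal of an admissible function is admissible if its modulus is bounded below by a multiple of a power of $\langle\eta\rangle^{-1}$.

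Let $\iota_1=-\iota_2$. Then
\[
\Omega=\iota_0\Lambda(\eta)+\iota_2\int_0^1\eta\cdot\nabla\Lambda(\xi+\theta\eta)\,d\theta
\]
is admissible by Peetre's inequality. Since $|\nabla\Lambda|\le\la$, we have $|\Omega|\ge\langle\la\eta\rangle-\la|\eta|\gtrsim\langle\eta\rangle^{-1}$. So $1/\Omega$ is admissible.

Let $\iota_1=\iota_2$. Then $\Omega/\Lambda(\xi)$ is admissible. The triangle inequality in $\R^{1+d}$ gives $\Lambda(\xi)+\Lambda(\xi+\eta)\ge(4+\la^2|\eta|^2)^{1/2}$, so that $|\Omega|\gtrsim\langle\eta\rangle^{-1}$. Also $\Lambda(\xi)\le|\Omega|+\langle\eta\rangle\lesssim\langle\eta\rangle^2|\Omega|$. Hence $\Lambda(\xi)/\Omega$ and $1/\Omega$ are admissible.

The symbols in question have the form $b(x,\xi)=\varphi(-i\nabla_x,\xi)f(x)$ with $\varphi$ admissible. For $j$ large, $\langle\eta\rangle^{-2j}\partial_\xi^\alpha\varphi$ is the Fourier transform in $\eta$ of a kernel with $L^1$ norm $O(\langle\xi\rangle^{-|\alpha|})$. The function $\partial_x^\beta\partial_\xi^\alpha b$ is the convolution of this kernel with $(1-\Delta)^j\partial^\beta f$, and the claim follows.
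\end{proof}

We fix an integer $K\ge1$ so large that the operator bounds above involve only the $W^{K,\infty}$ norms of $f$ and of the coefficients of first order operators such as $f\nabla$ and $f\Lambda$. We then set
\[
N=2K+40,\qquad m=N-12=N/2+K+8 .
\]
Exchanging $f$ and $g$ in $B$ only exchanges $\iota_0$ and $\iota_1$. Leibniz' rule therefore gives, for even $k$,
\begin{equation}\label{tame}
\|B(f,g)\|_k\lesssim\|f\|_{W^{k/2+K,\infty}}\|g\|_k+\|g\|_{W^{k/2+K,\infty}}\|f\|_k .
\end{equation}

\subsubsection{Strichartz estimates}
Let $d=3$ and $T_\la(\tau)=e^{-i\tau\Lambda/\la^2}$. Let $\Pi_j$, $j\ge0$, be a Littlewood--Paley partition adapted to $\Lambda(\xi)\sim2^j$. The Klein Gordon decay estimate \cite{GPW08,MNO03}, rescaled, reads
\[
\|T_\la(\tau)\Pi_j\|_{L^1\to L^\infty}\lesssim2^{5j/2}|\tau|^{-3/2}.
\]
The endpoint theorem of Keel and Tao \cite{KT98} then bounds $T_\la\Pi_j$ from $L^2$ to $L^2_\tau L^6_x$ by $C2^{5j/6}$. Summing over $j$,
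\begin{equation}\label{Str}
\|T_\la(\tau)f\|_{L^2(\R;W^{m,6})}\lesssim\|f\|_{m+1}.
\end{equation}
Interpolating the decay estimate with the $L^2$ bound, we also get
\begin{equation}\label{decay}
\|T_\la(\tau)g\|_{W^{m,6}}\le C_g|\tau|^{-1}\qquad\text{if }\hat g\in C_c^\infty .
\end{equation}

\subsubsection{The limit system}
\begin{lemma}\label{limwp}
For smooth $A_0=QA_0$ and $V_0=PV_0$, the system \eqref{lim} has a unique maximal smooth solution $(A,V)$. Let $\tau_1\le\tau_0<\tau^*$. Suppose that a gradient field $A'$ and a solenoidal field $V'$ solve \eqref{lim} on $[0,\tau_1]$ up to a residual $r$, and that $\|(A',V')\|_5\le R$. Then, on $[0,\tau_1]$,
\[
\|(A'-A,V'-V)\|_3\le C\big(\|(A'-A,V'-V)(0)\|_3+\sup\|r\|_3\big),
\]
where $C$ depends only on $R$, $\tau_0$ and $(A,V)$.
\end{lemma}

\begin{proof}
We have $PV_S=2\im\cP(\bar A,A)$ and $L_{V_L}V=P(V_L\cdot\nabla V)+\cP(V,V_L)$. Since $\nabla A$ is a Hessian, differentiation shows that $\dive\Theta(\nabla A)=0$. Hence
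\begin{equation}\label{cof}
\dive(\Theta(\nabla A)\bar A)=\Theta(\nabla A):\nabla\bar A .
\end{equation}
By \eqref{null} and \eqref{cof}, the fields $V_L$, $\cP(V,V_L)$ and $\cN(A)$ are polynomial maps of $(A,V)$ in $H^k$, $k\ge3$, with tame bounds. The transport terms are skew up to commutators, and $\|\Delta A\cdot\nabla\bar A\|_{k-1}\lesssim\|A\|_3\|A\|_{k+1}$. Thus, with $C$ depending on $k$ and $\|(A,V)\|_3$,
\begin{align*}
\tfrac{d}{d\tau}\|A\|_k^2+\mu\|\nabla A\|_k^2&\le C\|(A,V)\|_k^2,\\
\tfrac{d}{d\tau}\|V\|_k^2+\tfrac\mu2\|\nabla V\|_k^2&\le C\|(A,V)\|_k^2+C\mu\|\nabla A\|_k^2 .
\end{align*}
The first inequality plus a small multiple of the second is a closed estimate, and the Friedrichs scheme gives existence. The difference of two solutions satisfies the same two inequalities for $k=3$, with constants depending on the $H^5$ norms and with the additional term $\|r\|_3^2$. Indeed, the new transport term is bounded by
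\[
\|(V_L'-V_L)\cdot\nabla(A,V)\|_3\lesssim\|V_L'-V_L\|_3\|(A,V)\|_4 .
\]
Gronwall's lemma gives stability and uniqueness.
\end{proof}

\section{Uniform estimates}\label{S4}
We drop the superscript $\la$ and use the variables
\[
s=t/\la,\qquad v=\la u,\qquad E=\la^2\nabla\Phi,\qquad n=\rho-1=\dive E .
\]
Note that $\tau=\e^2s$. Define $h$ by $h(0)=0$ and $h'(n)=p'(\rho)/\rho$. The system becomes
\begin{equation}\label{fast}
\partial_sE+Q(\rho v)=0,\qquad\partial_sv+v\cdot\nabla v+\la^2\nabla h(n)=E+F,
\end{equation}
where $F=\la\mu\rho^{-1}\dive(\rho D(v))+\la^2\kappa\nabla\Delta n$. We put
\[
w=Qv,\qquad z=Pv=\e\zeta,\qquad U=w+i\Lambda E,\qquad D_s=\partial_s+v\cdot\nabla .
\]
Since $E$ is a gradient, $\|U\|_k^2=\|w\|_k^2+\|E\|_k^2+\la^2\|n\|_k^2$. The low and high norms of the solution are
\[
y=\e+\|(U,\zeta)\|_{W^{m,6}},\qquad\cH=\|(U,\zeta)\|_N .
\]
With these definitions $z$ behaves as a quadratic quantity:
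\begin{equation}\label{zq}
\|z\|_{W^{m,6}}\le y^2,\qquad\|z\|_N\le y\cH .
\end{equation}
If $F=0$ and the data are irrotational, then $z$ remains zero. In that case we may also take $\e=0$ and $\zeta=0$ in the definitions of $y$ and $\cH$.

\subsection{The modified energy}
\begin{proposition}\label{energy}
There are $y_0>0$ and real functionals of $(w,E,\zeta)$,
\[
\cE_w=\tfrac12\|U\|_N^2+\mathcal C_w,\qquad\cE_\zeta=\tfrac12\|\zeta\|_N^2+\mathcal C_\zeta,
\]
with the following properties when $y\le y_0$.
\begin{itemize}
\item[a)] $|\mathcal C_w|+|\mathcal C_\zeta|\lesssim y\cH^2$, and $\cE_w+\cE_\zeta$ is equivalent to $\cH^2$.
\item[b)] The derivatives of $\cE_w$ and $\cE_\zeta$ along the vector field of \eqref{fast} with $F=0$ are $O(y^2\cH^2)$.
\item[c)] The differentials of $\mathcal C_w$ and $\mathcal C_\zeta$ in a direction $(\dot w,0,\dot\zeta)$ are bounded by a multiple of
\[
y\|(U,\zeta)\|_{N+1}\|(\dot w,\dot\zeta)\|_{N-1}+\cH^2\|(\dot w,\dot\zeta)\|_{W^{m-4,6}} .
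\]
\end{itemize}
\end{proposition}

\begin{proof}
We take $F=0$, and $y_0$ so small that $\rho\ge1/2$ and $h'(n)\ge1/2$.

\medskip
\emph{Step 1. Equations for the derivatives.} By \eqref{PQ} and $\cP(w,w)=0$, the system \eqref{fast} gives $D_sn+\rho\dive w=0$ and
\begin{equation}\label{mat}
\begin{aligned}
D_sw-E+\la^2\nabla h(n)&=R_1:=\cP(z,w)+\cQ(v,z),\\
D_sE+w&=R_2:=\cP(v,E)-\cQ(v,E),\\
D_s\zeta&=R_3:=-\cP(\zeta,w)-\cQ(v,\zeta).
\end{aligned}
\end{equation}
By \eqref{null} and \eqref{zq}, $\|R_1\|_N\lesssim y^2\cH$ and $\|(R_2,R_3)\|_N\lesssim y\cH$. We differentiate these equations and use $\nabla n=\Delta E$. For $|\gamma|\le N$, the four quantities
\begin{equation}\label{four}
D_sw_\gamma-h'\Lambda^2E_\gamma,\qquad D_sE_\gamma+w_\gamma,\qquad D_s(\la n_\gamma)+\la\rho\dive w_\gamma,\qquad D_s\zeta_\gamma
\end{equation}
are then $O_2(y\cH)$. For $|\gamma|\le N/2+1$ they are also $O(y^2)$ in $L^\infty$.

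Write $\Lambda E_\gamma=\Lambda^{-1}E_\gamma-\la\nabla\Lambda^{-1}(\la n_\gamma)$. Both multipliers have symbols in $\cS^0$. Their commutators with $v\cdot\nabla$ and with $n\la\dive$ therefore have norm $O(y)$ on $L^2$. It follows that
\[
D_s\Lambda E_\gamma=-\Lambda^{-1}w_\gamma+\rho\la^2\Lambda^{-1}\Delta w_\gamma+O_2(y\cH)=-\rho\Lambda w_\gamma+O_2(y\cH).
\]
Set
\[
W_\gamma=\sqrt\rho\,w_\gamma+i\sqrt{h'}\,\Lambda E_\gamma=U_\gamma+O_2(y\cH),\qquad c=\sqrt{\rho h'}.
\]
The commutators of $\Lambda$ with $\sqrt\rho$ and $\sqrt{h'}$ have norm $O(y)$, so that
\begin{equation}\label{W}
D_sW_\gamma+ic\Lambda W_\gamma=O_2(y\cH).
\end{equation}
At low order we only need
\begin{equation}\label{Ueq}
\partial_sU+i\Lambda U=-Q(v\cdot\nabla v)-\la^2\nabla(h(n)-n)-i\Lambda Q(nv),
\end{equation}
whose right hand side is $O(y^2)$ in $W^{m-2,6}$.

\medskip
\emph{Step 2. The cubic terms.} For $|\alpha|\le N$ let
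\[
e_\alpha=\frac12\int\big(\rho|w_\alpha|^2+|E_\alpha|^2+\la^2h'n_\alpha^2\big)dx .
\]
Using \eqref{mat} and the first equation of \eqref{fast}, we find
\begin{align*}
\frac{de_\alpha}{ds}={}&\int n\,w_\alpha\cdot E_\alpha-\int E_\alpha\cdot\partial^\alpha(v\dive E)\\
&+\int\rho w_\alpha\cdot\big(\partial^\alpha R_1-[\partial^\alpha,v\cdot\nabla]w-\la^2[\partial^\alpha,h']\nabla n\big)\\
&-\la^2\int h'n_\alpha\big([\partial^\alpha,v\cdot\nabla]n+[\partial^\alpha,n]\dive w\big)\\
&+\la^2\int\Big(\nabla(\rho h')\cdot w_\alpha\,n_\alpha+\tfrac12(h'-\rho h'')\,n_\alpha^2\dive w\Big).
\end{align*}
Only one term contains $N+1$ derivatives of $E$ without a factor $\la$. Since $E_\alpha$ is a gradient, it equals
\[
-\int(v\cdot E_\alpha)\dive E_\alpha=\int\nabla v:\big(E_\alpha\otimes E_\alpha-\tfrac12|E_\alpha|^2I\big).
\]
We now drop $R_1$, replace $v$ by $w$, and expand the functions of $n$ at $n=0$. By \eqref{zq} and the Moser estimates, the error is $O(y^2\cH^2)$.

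What remains is a finite sum, with bounded coefficients, of integrals of three factors. One factor is a component of $w_\beta$ or $E_\beta$ with $|\beta|\le N/2+1$. Each of the other two is a component of $w_\gamma$, $E_\gamma$ or $\la n_\gamma$ with $|\gamma|\le N$.

We express the first factor through $U_\beta$ and the other two through $W_\gamma$, at the cost of another error $O(y^2\cH^2)$. This gives a sum of terms $\int fg_1g_2$. Here $f$ is a component of $\varphi U_\beta$, each $g_j$ is a component of some $\varphi W_\gamma$, complex conjugates are allowed, and each $\varphi$ is one of the multipliers $1$, $\Lambda^{-1}$, $\la\partial_k\Lambda^{-1}$. The commutators of $\varphi$ with $v\cdot\nabla$ and $c\Lambda$ have norm $O(y)$. So by \eqref{W} and \eqref{Ueq} there are signs $\iota_j$ such that
\begin{gather*}
\|f\|_{W^{K,\infty}}\lesssim y,\qquad\|\partial_sf+i\iota_0\Lambda f\|_{W^{K,\infty}}\lesssim y^2,\\
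g_j=O_2(\cH),\qquad D_sg_j+i\iota_jc\Lambda g_j=O_2(y\cH).
\end{gather*}

\medskip
\emph{Step 3. Removal of the cubic terms.} Define $B$ with these signs, and let $c'=c-1$. By \eqref{hom}, Lemma \ref{symb} and integration by parts,
\[
\frac d{ds}\int(B_fg_1)g_2=-i\int fg_1g_2+\int(Jg_1)g_2+O(y^2\cH^2),
\]
where
\[
J=[v\cdot\nabla,B_f]+(\dive v)B_f-i\big(\iota_1B_fc'\Lambda+\iota_2\Lambda c'B_f\big).
\]
We claim that $J$ has norm $O(y^2)$ on $L^2$. For the first two terms this follows from Lemma \ref{symb}. Next,
\[
\Lambda c'B_f=B_fc'\Lambda+[c'\Lambda,B_f]+[\Lambda,c']B_f,
\]
and the last two operators have norm $O(y^2)$. We are left with $(\iota_1+\iota_2)B_fc'\Lambda$. It vanishes if $\iota_1=-\iota_2$. If $\iota_1=\iota_2$, then $B_fc'\Lambda=(B_f\Lambda)c'+B_f[c',\Lambda]$ has norm $O(y^2)$ by the last statement of Lemma \ref{symb}. This proves the claim.

We define $\cE_w$ as $\sum_{|\alpha|\le N}e_\alpha$ minus the real part of the corresponding combination of the integrals $i\int(B_fg_1)g_2$. It satisfies b).

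\medskip
\emph{Step 4. The solenoidal part.} From $\partial_s\zeta+P(v\cdot\nabla\zeta+\zeta_k\nabla w_k)=0$ we get
\[
\frac12\frac d{ds}\int|\zeta_\alpha|^2=\frac12\int|\zeta_\alpha|^2\dive w-\int\zeta_\alpha\cdot\big([\partial^\alpha,v\cdot\nabla]\zeta+\partial^\alpha(\zeta_k\nabla w_k)\big).
\]
Since $\dive\zeta_\alpha=0$, the term with $N+1$ derivatives of $w$ equals $\int(\zeta_\alpha\cdot\nabla\zeta_k)\partial^\alpha w_k$. Replacing $v$ by $w$ costs $O(y^2\cH^2)$. We are left with terms $\int\partial^\beta w_j\,\partial^\gamma\zeta_k\,\partial^\alpha\zeta_l$, where $|\beta|,|\gamma|\le N$ and $|\beta|+|\gamma|\le N+1$.

For any function $f$ we have $\frac d{ds}\int f=\int(D_sf+f\dive v)$. We apply this together with \eqref{four}, placing in $L^\infty$ the factor of order $\min(|\beta|,|\gamma|)\le N/2$. The result is
\[
\frac d{ds}\int\partial^\beta E_j\,\partial^\gamma\zeta_k\,\partial^\alpha\zeta_l=-\int\partial^\beta w_j\,\partial^\gamma\zeta_k\,\partial^\alpha\zeta_l+O(y^2\cH^2).
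\]
The corresponding combination of the integrals on the left defines $\mathcal C_\zeta$, and b) follows.

\medskip
\emph{Step 5. Properties a) and c).} Each term of $\mathcal C_w$ and $\mathcal C_\zeta$ has one factor of low order and two factors estimated in $L^2$. This gives a), after decreasing $y_0$. A variation of the low order factor produces the second term in c). If another factor is varied, we place the variation in $H^{-1}$ and the remaining high order factor in $H^1$. Since $B_f$ is bounded on $H^{\pm1}$, this produces the first term in c).
\end{proof}

\subsection{Consequences of the uniform estimate}
\begin{proposition}\label{high}
Assume \eqref{ID} and either {\rm(I)} or {\rm(V)}. For every $R$ there is $C_R$ with the following property. If $\la$ is small, depending on $R$, and $y\le R\e$ for $0\le\tau\le\tau_1$, then on this interval
\[
\cH+\sqrt\kappa\,\la\|\nabla n\|_N\le C_Re^{C_R\tau}\e .
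\]
\end{proposition}

\begin{proof}
By \eqref{ID} the left hand side is $O(\e)$ at $\tau=0$. In case (I) the claim follows from Proposition \ref{energy} and Gronwall's lemma, because $y^2\,ds\le R^2d\tau$.

In case (V) we have $\la=\e^2$ and
\[
F=\la\mu\big(\Delta w+\tfrac12\Delta z\big)+\la^2\kappa\nabla\Delta n+F',\qquad F'=\la\mu D(v)\nabla\log\rho .
\]
Let $\cG=\|(U,\zeta)\|_{N+1}+\la\|n\|_{N+2}$. Then $\cG^2$ is equivalent to
\begin{equation}\label{G}
\cH^2+\|\nabla w\|_N^2+\|\nabla\zeta\|_N^2+\|n\|_N^2+\la^2\|\Delta n\|_N^2 .
\end{equation}
We denote by $\mathcal R$ any quantity bounded by $C_R(\la\cH^2+\la y\cG^2)$.

The force $F$ adds $(\dot w,\dot\zeta)=(QF,PF/\e)$ to the inviscid vector field. We have $\|F'\|_{N-1}\lesssim\la y(\cH+\|n\|_N)$ and $y\le R\e$. Hence
\[
\|(\dot w,\dot\zeta)\|_{N-1}\le C_R\la\cG,\qquad\|(\dot w,\dot\zeta)\|_{W^{m-4,6}}\le C_R\la y .
\]
Properties b) and c) of Proposition \ref{energy} now give
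\[
\frac{d\cE_w}{ds}=\langle w,F\rangle_N+\mathcal R,\qquad\frac{d\cE_\zeta}{ds}=\e^{-1}\langle\zeta,F\rangle_N+\mathcal R .
\]

The continuity equation gives
\begin{equation}\label{cont}
D_sn_\alpha+\dive w_\alpha=O_2(y\cG),\qquad|\alpha|\le N .
\end{equation}
We use this in the capillary term $-\la^2\kappa\langle\dive w,\Delta n\rangle_N$ and integrate the transport term by parts. Since $\la\|\nabla n\|_N^2\le\la\|n\|_N\|\Delta n\|_N\lesssim\cG^2$, we obtain
\begin{equation}\label{V1}
\frac d{ds}\Big(\cE_w+\frac{\kappa\la^2}2\|\nabla n\|_N^2\Big)+\la\mu\|\nabla w\|_N^2\le\mathcal R .
\end{equation}
Next, $\e^{-1}|\langle\zeta,F'\rangle_N|\le C_R\la(\cH+\|n\|_N)\|\zeta\|_{N+1}$. Young's inequality gives
\begin{equation}\label{V2}
\frac{d\cE_\zeta}{ds}+\frac{\la\mu}4\|\nabla\zeta\|_N^2\le C_R\la\|n\|_N^2+\mathcal R .
\end{equation}

To dissipate the density we use the cross term $\mathcal X=\la\langle w,\nabla n\rangle_N$, as in the entropy of Bresch, Desjardins and Lin \cite{BDL03}. The divergence of the momentum equation is
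\[
D_s\dive w=n-\la^2\Delta h(n)+\dive F-\partial_jv_k\partial_kv_j .
\]
Combining it with \eqref{cont} and with $\|F'\|_{N-1}\|n\|_{N+2}\lesssim y\cG^2$, we get
\begin{align*}
\frac d{ds}\langle\dive w,n\rangle_N={}&\|n\|_N^2+\la^2\|\nabla n\|_N^2+\kappa\la^2\|\Delta n\|_N^2\\
&+\la\mu\langle\dive w,\Delta n\rangle_N-\|\dive w\|_N^2+O(y\cG^2).
\end{align*}
Therefore, with $C$ independent of $R$,
\begin{equation}\label{V3}
\frac{d\mathcal X}{ds}+\la\Big(\|n\|_N^2+\frac\kappa2\la^2\|\Delta n\|_N^2\Big)\le C\la\|\nabla w\|_N^2+\mathcal R .
\end{equation}

Choose $\theta_1>0$ small depending on $\mu$ and $\kappa$, and then $\theta_2>0$ small depending also on $R$. For small $\la$, the functional
\[
\mathcal F=\cE_w+\tfrac12\kappa\la^2\|\nabla n\|_N^2+\theta_1\mathcal X+\theta_2\cE_\zeta
\]
is equivalent to $\cH^2+\la^2\|\nabla n\|_N^2$, with constants depending on $R$. By \eqref{G} and \eqref{V1}--\eqref{V3},
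\[
\frac{d\mathcal F}{ds}+c_R\la\cG^2\le C_R\la\cH^2+C_R\la y\cG^2
\]
for some $c_R>0$. The last term is absorbed when $\la$ is small. Since $\la\,ds=d\tau$, Gronwall's lemma concludes the proof.
\end{proof}

\section{Convergence of the oscillations and of the solenoidal velocity}\label{S5}
We normalize the unknowns by
\[
\psi=\frac{w+iE}{2\e},\qquad Z=\frac z{\e^2},\qquad\wt=\frac w\e=2\re\psi,\qquad\Et=\frac E\e=2\im\psi .
\]
In this section $V_S$ and $V_L$ are computed from $(\psi,Z)$ in place of $(A,V)$.

\begin{proposition}\label{aver}
Assume {\rm(I)} or {\rm(V)}, and suppose that $(\psi,Z)$ is uniformly bounded in $H^N$ for $0\le\tau\le\tau_1$. Then there are a gradient field $A'=e^{is}\psi+O(\e)$ and a solenoidal field $V'=Z+O(\e)$ which solve \eqref{lim} with a residual $O(\e+|a^{-2}-\sigma|)$. All these bounds hold in $H^5$.
\end{proposition}

\begin{proof}
Remainders are measured in Sobolev norms. The whole computation loses fewer than twenty derivatives, and $N\ge40$. Recall that $\la^2=\e^2a^{-2}$ and $\la\mu=\e^2\mu$. Using also $P(v\cdot\nabla v)=L_vz$, we deduce from \eqref{fast} that
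\begin{align}
\partial_s\psi+i\psi&=\e\cB_2+\e^2\cB_3+O(\e^3),\label{psi}\\
\partial_sZ&=-\e L_{\wt}Z+\e^2\Big(\frac\mu2\Delta Z-L_ZZ+\mu P(\Delta\Et\cdot\nabla\wt)\Big)+O(\e^3),\label{Z}
\end{align}
where
\begin{align*}
2\cB_2&=-\tfrac12\nabla|\wt|^2-iQ(\wt\dive\Et),\\
2\cB_3&=-Q\big(Z\cdot\nabla\wt+\wt\cdot\nabla Z+iZ\dive\Et\big)-a^{-2}\Delta\Et+\mu\Delta\wt .
\end{align*}

\medskip
\emph{Step 1. Averaging.} Let $\Psi(\psi,Z)$ be a polynomial term. In the equation for $\psi$ we set $\Psi^\theta=e^{i\theta}\Psi(e^{-i\theta}\psi,Z)$. In the equation for $Z$ we set $\Psi^\theta=\Psi(e^{-i\theta}\psi,Z)$. Let $\Av\Psi$ be the mean of $\Psi^\theta$ over $\theta\in[0,2\pi]$.

Since $\Psi^\theta$ is a trigonometric polynomial, there is a polynomial $\Psi_1$ with $\partial_\theta\Psi_1^\theta=\Psi^\theta-\Av\Psi$. The leading part of \eqref{psi}--\eqref{Z} is the rotation $\psi\mapsto e^{-is}\psi$. Hence subtracting $\e^2\Psi_1$ from the unknown replaces a term $\e^2\Psi$ in its equation by $\e^2\Av\Psi+O(\e^3)$. It remains to remove the terms of order $\e$ and to compute the averages.

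\medskip
\emph{Step 2. The second order oscillations.} Put $G=\psi\cdot\nabla\psi=\frac12\nabla(\psi\cdot\psi)$ and $S=\cQ(\psi,\psi)$. By the symmetry of $\cQ$, the field $\cQ(\bar\psi,\psi)$ is real. Therefore
\begin{equation}\label{quad}
\tfrac12\nabla|\wt|^2=2\re G+\nabla|\psi|^2,\qquad Q(\wt\dive\Et)=2\im(G+S)+QV_S .
\end{equation}
Define $\chi=(w_2+iE_2)/2$, where
\[
w_2=2\im\big(G+\tfrac13S\big)-QV_S,\qquad E_2=-2\re\big(G+\tfrac23S\big)+\nabla|\psi|^2 .
\]
Let a dot denote the derivative along $\theta\mapsto e^{-i\theta}\psi$. Then $\dot G=-2iG$ and $\dot S=-2iS$, and \eqref{quad} gives
\[
\dot w_2-E_2=-\tfrac12\nabla|\wt|^2,\qquad\dot E_2+w_2=-Q(\wt\dive\Et).
\]
This says that $\partial_\theta\chi^\theta=\cB_2^\theta$. With $d$ denoting the real differential in $\psi$, it follows that
\[
(\partial_s+i)(\psi-\e\chi)=\e^2\big(\cB_3-d\chi[\cB_2]\big)+O(\e^3).
\]
Moreover $\partial_\theta\big(d\chi^\theta[\chi^\theta]\big)=\big(d\cB_2[\chi]+d\chi[\cB_2]\big)^\theta$, and this has mean zero. So the averaged right hand side is $\e^2\Av(\cB_3+d\cB_2[\chi])$, where
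\[
2\,d\cB_2[\chi]=-\nabla(\wt\cdot w_2)-iQ(\wt\dive E_2+w_2\dive\Et).
\]

\medskip
\emph{Step 3. The envelope equation.} Let $Y=Z-QV_S=V_L-V_S$. Collecting the terms that are homogeneous of degree one in the phase of $\psi$, we get
\begin{equation}\label{av}
2\Av(\cB_3+d\cB_2[\chi])=(\mu+ia^{-2})\Delta\psi-I_0-I(G;1,1)-I(S;\tfrac13,\tfrac23),
\end{equation}
where
\begin{align*}
I_0&=Q\big(\psi\cdot\nabla Y+Y\cdot\nabla\psi+Y\dive\psi+i\psi\Delta|\psi|^2\big),\\
I(X;c_1,c_2)&=-i\big(c_1\nabla(\bar\psi\cdot X)+c_2Q(\bar\psi\dive X)-c_1Q(X\dive\bar\psi)\big).
\end{align*}
For a gradient field $X$, the definition and the symmetry of $\cQ$ give
\begin{equation}\label{IX}
I(X;c_1,c_2)=-i(c_1+c_2)Q(\bar\psi\cdot\nabla X)-i(c_2-c_1)\cQ(\bar\psi,X).
\end{equation}
The same symmetry gives $I_0=Q\big(2Y\cdot\nabla\psi+\psi\dive(Y+i\nabla|\psi|^2)\big)$.

Let $M=\nabla\psi$, a symmetric matrix. Then
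\[
G=M\psi,\qquad Y=V_L+i(M\bar\psi-\bar M\psi),\qquad\nabla|\psi|^2=M\bar\psi+\bar M\psi .
\]
Since $\dive V_L=0$, we obtain
\[
I_0=2Q(V_L\cdot\nabla\psi)+2iQ\big(M^2\bar\psi-M\bar M\psi+\psi\dive(M\bar\psi)\big).
\]
The tensor $\nabla M$ is totally symmetric, so
\[
\bar\psi\cdot\nabla(M\psi)-\psi\cdot\nabla(M\bar\psi)=M^2\bar\psi-M\bar M\psi .
\]
Together with \eqref{IX}, this yields
\[
I_0+I(G;1,1)=2Q(V_L\cdot\nabla\psi)+2i\cQ(\psi,M\bar\psi).
\]

The remaining second derivatives of $\psi$ also cancel. Indeed, $\dive S=(\tr M)^2-\tr M^2$, and
\begin{align*}
2\dive\cQ(\psi,M\bar\psi)&=\bar\psi\cdot\nabla\dive S+2\big((\tr M)M-M^2\big):\bar M,\\
\dive(\bar\psi\cdot\nabla S)&=\bar\psi\cdot\nabla\dive S+\nabla S:\bar M .
\end{align*}
We subtract these identities and use $2((\tr M)M-M^2)=(\dive S)I-2\Theta(M)$ and \eqref{cof}. This gives
\[
2\cQ(\psi,M\bar\psi)-Q(\bar\psi\cdot\nabla S)=\cQ(\bar\psi,S)-2Q(\Theta(M)\bar\psi).
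\]
By \eqref{IX}, $I(S;\frac13,\frac23)=-iQ(\bar\psi\cdot\nabla S)-\frac i3\cQ(\bar\psi,S)$. Hence \eqref{av} becomes
\[
\Av(\cB_3+d\cB_2[\chi])=\tfrac12(\mu+ia^{-2})\Delta\psi-Q(V_L\cdot\nabla\psi)+i\cN(\psi).
\]

\medskip
\emph{Step 4. The solenoidal velocity.} We have $\partial_s\Et=-\wt-\e Q(\wt\dive\Et)+O(\e^2)$. Therefore \eqref{Z} gives
\begin{align*}
\partial_s(Z-\e L_{\Et}Z)=\e^2\Big(&\frac\mu2\Delta Z-L_ZZ+\mu P(\Delta\Et\cdot\nabla\wt)\\
&+L_{Q(\wt\dive\Et)}Z+L_{\Et}L_{\wt}Z\Big)+O(\e^3).
\end{align*}
By \eqref{quad}, the mean of $Q(\wt\dive\Et)$ is $QV_S$. By \eqref{Lie}, the mean of $L_{\Et}L_{\wt}$ is
\[
i(L_{\bar\psi}L_\psi-L_\psi L_{\bar\psi})=-L_{V_S}.
\]
The mean of $\Delta\Et\cdot\nabla\wt$ is $2\im(\Delta\psi\cdot\nabla\bar\psi)$. Since $Z-QV_S+V_S=V_L$, the averaged right hand side is
\[
\e^2\Big(\frac\mu2\Delta Z-L_{V_L}Z+2\mu P\im(\Delta\psi\cdot\nabla\bar\psi)\Big).
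\]

Let $\psi'$ and $V'$ be the corrected unknowns, including the corrections of Step 1, and let $A'=e^{is}\psi'$. They differ from $\psi$ and $Z$ by $O(\e)$, so we may insert them in the averaged terms at the cost of $O(\e^3)$. The averaged system is invariant under constant phase rotations. Dividing by $\e^2$ gives the claim.
\end{proof}

\section{Dispersion for large times}
In this section $d=3$, $F=0$ and $z=0$. We use the time $\tau=\la t=\la^2s$ and the unknown $\cU=U/\la$, and we take $y=\|U\|_{W^{m,6}}$. For an interval $I=[\tau_0,\tau_1]$ put
\[
H_I=\sup_I\|\cU\|_N,\qquad\Sigma_I=\|\cU\|_{L^2(I;W^{m,6})}.
\]
Since $\int y^2ds=\Sigma_I^2$, Proposition \ref{energy} shows that, as long as $y\le y_0$,
\begin{equation}\label{HI}
H_I\le C_1\|\cU(\tau_0)\|_N\,e^{C_1\Sigma_I^2},
\end{equation}
with $C_1\ge1$ independent of $\la$.

\begin{proposition}\label{tail}
There is $c_0>0$, independent of $\la\in(0,1]$, with the following property. Suppose that
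\begin{gather*}
\|\cU(\tau_0)\|_N\le H,\qquad\|T_\la(\cdot)\,\cU(\tau_0)\|_{L^2(0,\infty;W^{m,6})}+\la H^2\le\delta,\\
(1+H)\delta+\la H\le c_0 .
\end{gather*}
Then the solution is global and scatters. Moreover, for $\tau\ge\tau_0$,
\[
\|\cU(\tau)\|_N\lesssim H,\qquad\|T_\la(-\tau)\cU(\tau)-T_\la(-\tau_0)\cU(\tau_0)\|_{m+1}\lesssim\delta .
\]
\end{proposition}

\begin{proof}
The quadratic part of the right hand side of \eqref{Ueq} is
\[
-\tfrac12\nabla|w|^2-\tfrac12\la^2h''(0)\nabla n^2-i\Lambda Q(nw).
\]
The rest is $O(y^2\cH)$ in $H^{m+1}$. The quadratic part is a finite sum of terms $\varphi(fg)$. Here $\varphi$ is a multiplier bounded from $H^{m+2}$ to $H^{m+1}$, uniformly in $\la$, and $f,g$ are components of $U$, of $\dive\Lambda^{-1}U$, or of their conjugates.

Let $\iota_0,\iota_1$ be the signs for which $\partial_sf+i\iota_0\Lambda f$ and $\partial_sg+i\iota_1\Lambda g$ are at least quadratic, and let $\iota_2=-1$. Let $\Gamma$ be the sum of the terms $i\varphi B(f,g)$. By \eqref{hom}, $(\partial_s+i\Lambda)\Gamma$ equals the quadratic part, plus terms in which $f$ or $g$ is replaced by the nonlinearity in its equation.

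We apply \eqref{tame} with $k=m+2$. Since $k/2+K+4\le m$ and $k+3\le N$, we obtain
\begin{equation}\label{NF}
\|\Gamma\|_{m+1}\lesssim y\cH,\qquad\|(\partial_s+i\Lambda)(U-\Gamma)\|_{m+1}\lesssim y^2\cH .
\end{equation}
Divide by $\la$ and pass to the time $\tau$. Duhamel's formula, \eqref{Str} and Minkowski's inequality give, after enlarging $C_1$,
\begin{equation}\label{SI}
\Sigma_I\le C_1\big(\delta+\la H_I\Sigma_I+H_I\Sigma_I^2\big).
\end{equation}

Suppose that $H_I\le4C_1H$ and $\Sigma_I\le4C_1\delta$. If $c_0$ is small, then $y\le C\la H_I\le y_0$. The inequalities \eqref{HI} and \eqref{SI} then improve the bounds to $H_I\le2C_1H$ and $\Sigma_I\le2C_1\delta$. By continuity and Remark \ref{loc}, the solution is global and these bounds hold on $[\tau_0,\infty)$.

By \eqref{NF}, the variation of $T_\la(-\tau)\cU(\tau)$ in $H^{m+1}$ is $O(\la H^2+H\delta^2)=O(\delta)$. Again by \eqref{NF}, $T_\la(-\tau)(U-\Gamma)$ converges in $H^{m+1}$ as $\tau\to\infty$. For fixed $\la$ the function $y$ is Lipschitz and square integrable in time. Hence $y\to0$, and so $\Gamma\to0$. Thus $T_\la(-\tau)\cU(\tau)$ converges in $H^{m+1}$, and by interpolation in $H^{N-1}$.
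\end{proof}

We shall also need the radial solutions of \eqref{lim}, for $d=2,3$. If $f$ and $g$ are radial functions, then $fx$ and $gx$ are gradients, and
\[
\cQ(fx,gx)=(d-1)fg\,x,\qquad\Theta(\nabla(fx))\,x=\tfrac12(d-1)(d-2)f^2x .
\]
Hence
\[
\cN(fx)=\tfrac16(d-1)(d-4)|f|^2f\,x=-\tfrac13|f|^2f\,x .
\]
The Stokes drift of $fx$ is radial, so $PV_S=0$. Also $\Delta(fx)=(f''+\frac{d+1}{r}f')\,x$, where $r=|x|$. Therefore, when $\mu=0$, the pair $(A,V)=(fx,0)$ solves \eqref{lim} if the radial function $f$ solves
\begin{equation}\label{NLS5}
i\partial_\tau f+\frac\sigma2\Delta f=\frac13|f|^2f\qquad\text{in }\R^{d+2}.
\end{equation}

\section{Proof of the Main Theorems}
\subsection{Proof of Main Theorem \ref{M1}}
{\bf(i), (ii)} Let $R=2+\sup_{[0,\tau_0]}\|(2A,V)\|_{W^{m,6}}$. By \eqref{ID}, $y<R\e$ at $\tau=0$ when $\la$ is small. Consider any interval $[0,\tau_1]\subset[0,\tau_0]$ on which the solution exists and $y\le R\e$.

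By Proposition \ref{high}, $(\psi,Z)$ is bounded in $H^N$ on this interval, uniformly in $\la$ and $\tau_1$. By Proposition \ref{aver} and Lemma \ref{limwp}, $(e^{is}\psi-A,Z-V)\to0$ in $H^3$, uniformly on $[0,\tau_1]$ and with a rate independent of $\tau_1$. Interpolation gives the same convergence in $H^{N-1}$. Furthermore
\begin{equation}\label{Upsi}
\|U/\e-2\psi\|_{N-2}=\|(\Lambda-1)\Et\|_{N-2}\lesssim\la^2\|\Et\|_N .
\end{equation}
Since $H^{N-2}\subset W^{m,6}$, we conclude that $y\le(R-\frac12)\e$ on $[0,\tau_1]$ for small $\la$. By continuity and Remark \ref{loc} we may take $\tau_1=\tau_0$. In the original variables,
\[
\psi=\frac{Qu+i\la\nabla\Phi}{2a},\qquad Z=\frac{Pu}{\la a^2},\qquad\rho-1=\e\dive\Et,
\]
which gives (i) and (ii).

\medskip
\noindent{\bf(iii)} The second equation of \eqref{mat} holds also when $F\ne0$. With the notation of Section \ref{S5},
\[
R_2=\e^2(PV_S-2\im S)+O(\e^3),\qquad D_s\re S=2\im S+O(\e).
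\]
Along a particle path $dx/ds=v(s,x)$ we therefore have
\[
\frac d{ds}\big(x+E(s,x)+\e^2\re S(s,x)\big)=\e^2(Z+PV_S)(s,x)+O(\e^3).
\]
The two corrections on the left are $O(\e)$. By (ii), $Z+PV_S$ converges uniformly to the Lipschitz field $V_L$ of the limit system. Gronwall's lemma in the time $\tau$ gives (iii). \qed

\subsection{Proof of Corollary \ref{cor}}
{\bf(i)} Take $a=\la^{-1/2}$. Then $A_0=0$, so $A=0$ and \eqref{lim} reduces to \eqref{NS}.

\medskip
\noindent{\bf(ii)} Take $a=\la^{-1/2}$. Let $A_0\ne0$ be a small Schwartz gradient field whose Fourier transform is supported in $\{\xi_1>0\}$. Choose the data so that the quotients in \eqref{ID} equal $A_0$ and $V_0$. By Plancherel's theorem,
\begin{align*}
\int\im(\bar A_0\cdot\nabla A_0)\,dx&=(2\pi)^{-d}\int\xi\,|\hat A_0|^2d\xi\ne0,\\
\int\im(\Delta A_0\cdot\nabla\bar A_0)\,dx&=(2\pi)^{-d}\int\xi\,|\xi|^2|\hat A_0|^2d\xi\ne0 .
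\end{align*}
A Schwartz field with nonzero integral is not a gradient, because its Fourier transform cannot be parallel to $\xi$ near the origin. So both integrands have a nonzero solenoidal part.

If $\mu>0$, take $V_0=0$. Then \eqref{lim} gives $\partial_tV(0)\ne0$, whereas the solution of \eqref{NS} is zero.

If $\mu=0$, let $X=PV_S(0)$ and choose $x_0$ with $X(x_0)\ne0$. Let $e\ne0$ be orthogonal to $X(x_0)$. Take a solenoidal $V_0\in C_c^\infty$ equal to $((x-x_0)\cdot X(x_0))^2e$ near $x_0$. Then $\curl V_0(x_0)=0$, and so $\curl L_XV_0=X\cdot\nabla\curl V_0\ne0$ at $x_0$. The values of $\partial_tV(0)$ given by \eqref{lim} and by \eqref{NS} differ by $L_XV_0\ne0$.

\medskip
\noindent{\bf(iii)} Here $\sigma=0$. Let $A_0=f_0x$, with $f_0\ne0$ a radial Schwartz function, and let $V_0=0$. By \eqref{NLS5},
\[
A(\tau)=e^{-i\tau|f_0|^2/3}A_0 .
\]
So $\tau^*=\infty$ and $\|\nabla A(\tau)\|_{L^\infty}\to\infty$ as $\tau\to\infty$. On each bounded interval of $\tau$, Main Theorem \ref{M1} gives $u=2a\re(e^{-it/\la}A)+o(a)$ in $W^{1,\infty}$. The phase $t/\la$ makes a full turn while $\tau$ changes by $2\pi\e^2$. A fixed value of $\tau$ corresponds to $t=\tau/(\la a^2)\to0$. A diagonal argument gives the times $t_\la$. \qed

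\subsection{Proof of Main Theorem \ref{M2}}
{\bf(i)} Apply Proposition \ref{tail} with $\tau_0=0$ and $H=\|\cU(0)\|_N$. By \eqref{Str} we may take $\delta=CH$, and the hypothesis holds when $H\le\delta_0$ with $\delta_0$ small.

\medskip
\noindent{\bf(ii)} It suffices to treat a sequence $\la\to0$ with irrotational data satisfying \eqref{ID} for $a=1$. The existence of $\delta_1$ and $\la_1$ then follows by contradiction.

For each fixed $\tau_0$, Main Theorem \ref{M1} and \eqref{Upsi} show that $\cU-2e^{-is}A\to0$ in $H^{N-2}$, uniformly on $[0,\tau_0]$. In particular, for small $\la$,
\[
\Sigma_{[0,\tau_0]}\le1+2\|A\|_{L^2(0,\infty;W^{m,6})}.
\]
By \eqref{HI} there is a constant $H$, \emph{independent of $\tau_0$}, such that $\|\cU\|_N\le H$ on $[0,\tau_0]$ once $\la$ is small enough. Passing to the limit, we get $\|A(\tau)\|_N\le H$ for all $\tau$.

The nonlinear terms in the equation for $A$ are bounded in $L^2$ by $C\|A\|_{W^{m,6}}^2\|A\|_N$, which is integrable in time. Hence $e^{-i\tau\Delta/2}A(\tau)$ converges to some $A_+$ in $L^2$, and by interpolation in $H^{N-1}$.

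Let $\delta>0$. Choose $g$ with $\hat g\in C_c^\infty$ and $\|A_+-g\|_{m+1}\le\delta$. Then choose $\tau_0$ so large that
\[
C_g\tau_0^{-1/2}\le\delta,\qquad\|e^{-i\tau\Delta/2}A(\tau)-A_+\|_{m+1}\le\delta\quad\text{for }\tau\ge\tau_0,
\]
where $C_g$ is the constant in \eqref{decay}. Since $|\Lambda(\xi)-1-\la^2|\xi|^2/2|\le\la^4|\xi|^4$, we have
\begin{equation}\label{prof}
T_\la(-\tau)\cU(\tau)-2e^{-i\tau\Delta/2}A(\tau)\longrightarrow0\quad\text{in }H^{m+1},\text{ uniformly on }[0,\tau_0].
\end{equation}
Thus $\|T_\la(-\tau_0)\cU(\tau_0)-2g\|_{m+1}\le5\delta$ for small $\la$. By \eqref{Str} and \eqref{decay},
\[
\|T_\la(\cdot)\,\cU(\tau_0)\|_{L^2(0,\infty;W^{m,6})}\lesssim\delta+\|T_\la(\cdot)g\|_{L^2(\tau_0,\infty;W^{m,6})}\lesssim\delta .
\]
If $\delta$ is small depending on $H$, and then $\la$ is small, Proposition \ref{tail} applies. The solution is global and scatters.

For $\tau\ge\tau_0$, both terms in \eqref{prof} stay within $O(\delta)$ of $2A_+$ in $H^{m+1}$. As $\delta$ is arbitrary, \eqref{prof} holds uniformly on $[0,\infty)$. Interpolation with the $H^N$ bound gives the convergence in $H^{N-1}$.

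\medskip
\noindent{\bf(iii)} We solve \eqref{NLS5} in $\R^5$, with $\sigma=1$, by the pseudoconformal transformation, following Cazenave and Weissler \cite{CW92}. Let $\ell=1+\nu\tau$ and
\[
f(\tau,r)=\ell^{-5/2}e^{i\nu r^2/(2\ell)}\phi(\tau/\ell,r/\ell).
\]
The half line $\tau\ge0$ corresponds to $0\le\tau'=\tau/\ell<1/\nu$, and the equation becomes
\[
i\partial_{\tau'}\phi+\tfrac12\Delta\phi=\tfrac13(1-\nu\tau')^3|\phi|^2\phi,\qquad\phi(0)=g .
\]
Here $g$ is viewed as a radial Schwartz function on $\R^5$. The coefficient of the nonlinearity is bounded by one, and $H^3(\R^5)$ is an algebra. So the local existence time has a lower bound depending only on $g$, and for large $\nu$ the solution exists on all of $[0,1/\nu]$. It is radial, and it remains bounded in the Schwartz class by the usual persistence of regularity and decay.

With $x'=x/\ell$, the envelope is
\[
A(\tau,x)=\ell^{-3/2}e^{i\nu\ell|x'|^2/2}\phi(\tau/\ell,|x'|)\,x' .
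\]
An $x$-derivative of the exponential produces a factor $i\nu x'$. Hence
\[
\|A(\tau)\|_{W^{k,6}(\R^3)}\le C_{k,\nu,g}\,\ell^{-1}\qquad\text{for every }k,
\]
and $A_0$ is dispersive.

Finally, $|A_0|=|g|\,|x|$ can be made as large as we wish, and a constant phase factor does not affect dispersiveness. So we may assume that $2\|\re A_0\|_{L^\infty}>2L+1$. The initial sound speed tends to $1$ as $\la\to0$. Therefore all data in a small enough ball given by (ii) have Mach number larger than $L$ when $\la$ is small. \qed

\end{document}
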